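\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\FF}{{\mathcal F}}
\newcommand{\GG}{{\mathcal G}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{\huge Cover-free families on few points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A family of sets is $r$-cover-free if none of its members lies in the union of at most $r$ others. On $n$ points the singletons give such a family of size $n$. Erd\H os, Frankl and F\"uredi conjectured in 1985 that there is no larger one when $n<(r+1)^2$. We prove this for every $r$. The threshold is exact when $r+1$ is a prime power and asymptotically exact in general. We also describe the extremal families for $n\le r^2+r+1$, and the families larger than $n$ for $n=(r+1)^2$.
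\end{abstract}

\section{Introduction}

\subsection{Notations}
Throughout, $\FF$ is a family of distinct subsets of an $n$-element set $V$ of \emph{points}. A subset of a member $F$ is an \emph{own} subset of $F$ if no other member contains it, and it is \emph{shared} otherwise. We only need own points and own pairs.

Let $r\ge1$. The family is \emph{$r$-cover-free} if no member is contained in the union of at most $r$ other members. In particular $\emptyset\notin\FF$. The largest size of such a family on $n$ points is denoted by $f_r(n)$. We always write
$$k:=r+1.$$
For vectors in $\mathbb R^V$ we use the standard inner product $\langle u,v\rangle$ and the Euclidean norm $\|v\|$.

\subsection{Own pairs and reciprocal degrees}
No pair of points is an own pair of two members. So a family is small if each of its members has many own pairs. Frankl, F\"uredi, Goorevitch, Holzman and Simonyi~\cite{FFGHS} base their study of triangle-free triple systems on this principle. Where own pairs do not suffice they add two devices. They split the system into connected components by means of the shared pairs, and they give a pair lying in $d$ triples the weight $1/d$ in each of them (see Sections~5 and~4 of~\cite{FFGHS}, respectively).

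We apply these ideas inside a single member $F$ of a cover-free family. The shared pairs split $F$ into components, and each point is weighted by the reciprocal of its degree. The degrees are taken with respect to a weighting of the other members, which we are free to choose. For the best choice, the reciprocal degrees behave like the incidence vector of a $k$-set all of whose pairs are own.

\subsection{When can the singletons be beaten?}
Clearly $f_r(n)\ge n$. Let $n(r)$ be the least $n$ with $f_r(n)>n$. In the language of group testing, $n(r)$ is the least number of tests with which an $r$-disjunct design handles more items than individual testing does. Erd\H os, Frankl and F\"uredi~\cite{EFF} conjectured that $n(r)/r^2\to1$ and, in a stronger form, that
\begin{equation}\label{eq:conj}
 n(r)\ge (r+1)^2 .
\end{equation}
Our main result, Theorem~\ref{thm:main}, is that~\eqref{eq:conj} holds for all $r$. Table~\ref{tab} lists what we prove in each range of $n$. Consequences for union-free families and frameproof codes are given in Section~\ref{sec:codes}.

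\begin{table}[ht]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c|c|c|c|}
\hline
$n$ & $f_r(n)$ & attained by & Theorem\\ \hline\hline
$n\le r^2+r$ & $n$ & the singletons only & \ref{thm:main}, \ref{thm:proj}\\ \hline
$n=r^2+r+1$ & $n$ & singletons, projective planes only & \ref{thm:main}, \ref{thm:proj}\\ \hline
$n<(r+1)^2$ & $n$ & the singletons & \ref{thm:main}\\ \hline
$n=(r+1)^2$ & $\le n+r+1$ & affine planes only & \ref{thm:aff}\\ \hline
$n=(1+o(1))r^2$ & $(1+o(1))n$ & the singletons & \ref{thm:above}\\ \hline
\end{tabular}
\caption{The largest $r$-cover-free families on $n$ points.}\label{tab}
\end{table}

\section{The starting case: all pairs are own}\label{sec:start}

Call a member of $\FF$ a \emph{line} if it has exactly $k$ points and all its pairs are own. Any other member covers at most one point of a line, so a family of lines is $r$-cover-free.

The following construction is classical, see~\cite{KS}. Let $p\ge k$ be a prime power and let $\alpha_1,\dots,\alpha_k$ be distinct elements of $\mathbb F_p$. The family $\LL_{p,k}$ has the point set $\{1,\dots,k\}\times\mathbb F_p$ and the members
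$$\{(i,a\alpha_i+b):1\le i\le k\},\qquad a,b\in\mathbb F_p .$$
These are $p^2$ lines on $kp$ points. If $p=k$, then adding the $k$ vertical sets $\{i\}\times\mathbb F_p$ gives an affine plane, with $k^2+k$ lines on $k^2$ points. Hence
\begin{equation}\label{eq:upper}
 n(r)\le kp\qquad\text{for every prime power } p\ge k .
\end{equation}

For families of lines the conjecture is easy. One way to see this is to apply the next lemma to their incidence vectors. It is a form of Rankin's bound~\cite{Ra} for vectors at pairwise obtuse angles.

\begin{lem}\label{lem:rankin}
Let $v_1,\dots,v_N\in\mathbb R^n$ be vectors with coordinate sum $k$ such that $\langle v_i,v_j\rangle\le1$ for $i\ne j$. If $N>n$, then $n\ge k^2$. If $N>n=k^2$, then there are disjoint index sets $I,J$ such that $(\frac1k,\dots,\frac1k)$ is a convex combination of the $v_i$, $i\in I$, and also of the $v_j$, $j\in J$.
\end{lem}

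\begin{proof}
Take a nontrivial linear dependence among the vectors. Summing the coordinates shows that its coefficients add up to $0$. After separating the positive coefficients from the negative ones and scaling, we get
$$z:=\sum_{i\in I}a_iv_i=\sum_{j\in J}b_jv_j ,$$
where $I\cap J=\emptyset$ and both sums are convex combinations. The coordinate sum of $z$ is $k$, so
$$k^2\le n\|z\|^2=n\sum_{i\in I,\,j\in J}a_ib_j\langle v_i,v_j\rangle\le n .$$
If $n=k^2$, then the first inequality is tight, so $z$ is constant.
\end{proof}

\section{Earlier results}

Cover-free families were introduced by Kautz and Singleton~\cite{KS} under the name of superimposed codes. The first quadratic bound, $n(r)\ge\binom{r+2}{2}$, is due to Bassalygo (see D'yachkov and Rykov~\cite{DR}). Its proof deletes a large member together with its points, which leaves an $(r-1)$-cover-free family.

Erd\H os, Frankl and F\"uredi~\cite{EFF} stated that $n(r)\ge(\frac56+o(1))r^2$ and that~\eqref{eq:conj} holds for $r\le3$. The case $r=4$ was settled by Huang and Hwang~\cite{HH}, and $r=5$ by Chen and Hwang~\cite{CH}. The best general bound known to us is that of Shangguan and Ge~\cite{SG},
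$$n(r)\ge\frac{15+\sqrt{33}}{24}\,r^2=(0.864\ldots)\,r^2 .$$
They delete the large members and count the own pairs of the others, using the Erd\H os--Gallai theorem on matchings. The loss in the constant comes from members whose size is between about $5r/3$ and $2r$. Such a member is too small to be deleted, yet it may have fewer own pairs than a line. Our proof of~\eqref{eq:conj} makes no distinction according to size.

\section{Fewer than $(r+1)^2$ points}\label{sec:main}

\begin{thm}\label{thm:main}
For every $r\ge1$,
$$f_r(n)=n\quad\text{for } n<(r+1)^2 .$$
Thus $n(r)\ge(r+1)^2$. Equality holds whenever $r+1$ is a prime power, and $n(r)=(1+o(1))r^2$ as $r\to\infty$.
\end{thm}

We will show that Lemma~\ref{lem:rankin} applies to every $r$-cover-free family, once the incidence vectors are replaced by suitable weights.

\subsection{Preparations for the proof: the graph of shared pairs}

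In this subsection and the next we fix a nonempty member $F$ with no own point, and put $\GG:=\FF\setminus\{F\}$. For $Y\subseteq F$ let $\rho(Y)$ be the least number of members of $\GG$ that cover $Y$. Subsets of shared sets are shared, so $\rho(Y)$ is also the least number of parts in a partition of $Y$ into shared sets.

Let $\Gamma$ be the graph on $F$ formed by the shared pairs. We call $Y$ \emph{connected} if $\Gamma[Y]$ is connected, and \emph{critical} if $\rho(Y\setminus\{x\})<\rho(Y)$ for every $x\in Y$.

The next lemma is the covering version of Gallai's theorem~\cite{Ga} on color-critical graphs with connected complement. In this generality it can be found in Stehl\'\i k~\cite{St} and Seb\H o~\cite{Se}. We include a proof by the same kind of exchange argument.

\begin{lem}\label{lem:gallai}
If $Y$ is nonempty, critical and connected, then $|Y|\ge2\rho(Y)-1$.
\end{lem}

\begin{proof}
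Call a partition of $Y$ into $\rho(Y)$ shared sets \emph{minimum}. Call it \emph{best} if, in addition, it has as few singleton parts as possible. Two singletons of a minimum partition are never adjacent in $\Gamma$, since they could be merged. It suffices to prove that a best partition has at most one singleton.

Suppose not. Choose a best partition $\PP$ and two of its singletons $\{u\},\{v\}$ so that the distance of $u$ and $v$ in $\Gamma[Y]$ is as small as possible. This distance is at least $2$. Let $w$ be the neighbor of $u$ on a shortest path to $v$. As $Y$ is critical, there is a minimum partition $\QQ$ with $\{w\}\in\QQ$.

Form a bipartite multigraph whose nodes are the parts of $\PP$ and the parts of $\QQ$, and in which each point of $Y$ is an edge joining the two parts that contain it. Let $K\subseteq Y$ be the edge set of the component of the node $\{u\}\in\PP$. Then $K$ is a union of parts in both partitions. They have equally many parts in $K$, for otherwise one of them could be improved. So using $\PP$ on $K$ and $\QQ$ outside $K$ gives a minimum partition. It cannot have both $u$ and $w$ as singletons, hence $w\in K$.

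Consider a path $\{u\},Q_1,P_1,\dots,Q_j,P_j$ in the multigraph, with $j\ge1$ and with consecutive edges
$$u=x_0,\ y_1,\ x_1,\ y_2,\ \dots,\ x_{j-1},\ y_j .$$
Assume that $P_i=\{y_i,x_i\}$ for all $i<j$. The \emph{shift} along this path replaces the parts $\{u\},P_1,\dots,P_j$ of $\PP$ by
$$\{x_0,y_1\},\ \dots,\ \{x_{j-1},y_j\},\ P_j\setminus\{y_j\}.$$
These sets are shared, because $\{x_{i-1},y_i\}\subseteq Q_i$. If $|P_j|=1$, the shift lowers the number of nonempty parts. If $|P_j|\ge3$, it keeps the number of parts and lowers the number of singletons. Hence $|P_j|=2$. By induction on the distance from $\{u\}$, all parts of $\PP$ in $K$ other than $\{u\}$ are pairs. In particular $v\notin K$.

Finally take a path from $\{u\}\in\PP$ to $\{w\}\in\QQ$. Its last edge is $w$, and its last node from $\PP$ is a pair $P_j=\{y_j,w\}$. The shift up to $P_j$ gives a best partition with the singletons $w$ and $v$. They are closer than $u$ and $v$, a contradiction.
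\end{proof}

\subsection{An inequality for reciprocal degrees}

Give each $G\in\GG$ a weight $\mu(G)\ge0$ in such a way that the degree
$$d(x):=\sum_{G\in\GG,\ x\in G}\mu(G)$$
is positive for every $x\in F$. For $Y\subseteq F$ define
$$W(Y):=\sum_{x\in Y}\frac1{d(x)},\qquad M(Y):=\sum_{G\in\GG,\ G\cap Y\ne\emptyset}\mu(G).$$

\begin{lem}\label{lem:recip}
For every $Y\subseteq F$,
$$M(Y)\,W(Y)\ge\rho(Y)^2 .$$
If equality holds, then all pairs in $Y$ are own pairs of $F$.
\end{lem}

\begin{proof}
We use induction on $|Y|$. The case $|Y|\le1$ is trivial, so let $|Y|\ge2$.

\medskip\noindent\textbf{Case 1} $Y$ is not critical.

Take $x\in Y$ with $\rho(Y\setminus\{x\})=\rho(Y)$. Deleting $x$ lowers $W$ and does not raise $M$. The induction hypothesis gives the inequality, and it is strict.

\medskip\noindent\textbf{Case 2} $Y$ is not connected.

Split $Y$ into nonempty sets $Y_1,Y_2$ such that all pairs between them are own. No member of $\GG$ meets both, so $M$, $W$ and $\rho$ are additive over this partition. By the Cauchy--Schwarz inequality and induction,
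$$\sqrt{M(Y)W(Y)}\ge\sqrt{M(Y_1)W(Y_1)}+\sqrt{M(Y_2)W(Y_2)}\ge\rho(Y).$$
Equality for $Y$ forces equality for $Y_1$ and $Y_2$, and then all pairs in $Y$ are own.

\medskip\noindent\textbf{Case 3} $Y$ is critical and connected.

Write $\rho=\rho(Y)$. Since $Y$ is critical and $|Y|\ge2$, we have $\rho\ge2$. Each point of $Y$ contributes exactly $1$ to the following sum, so Lemma~\ref{lem:gallai} gives
$$\sum_{G\in\GG}\mu(G)\,W(G\cap Y)=|Y|\ge2\rho-1 .$$
Hence some $G$ of positive weight that meets $Y$ satisfies $M(Y)W(G\cap Y)\ge2\rho-1$. Put $Z:=Y\setminus G$. Then $\rho(Z)\ge\rho-1\ge1$, so $W(Z)>0$. Also $M(Z)\le M(Y)-\mu(G)<M(Y)$. By induction,
$$M(Y)W(Y)>M(Y)W(G\cap Y)+M(Z)W(Z)\ge2\rho-1+(\rho-1)^2=\rho^2 ,$$
as required.
\end{proof}

\subsection{From sets to vectors}

\begin{lem}\label{lem:vec}
Let $\FF$ be $r$-cover-free. Each $F\in\FF$ can be assigned a nonnegative vector $v_F\in\mathbb R^V$, vanishing outside $F$, such that
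\begin{equation}\label{eq:vec}
 \sum_{x\in F}v_F(x)=k\qquad\text{and}\qquad\sum_{x\in G}v_F(x)^2\le1\ \text{ for all } G\in\FF\setminus\{F\}.
\end{equation}
Moreover, for distinct members $F,G$ we have
\begin{equation}\label{eq:inner}
 \langle v_F,v_G\rangle\le1 ,
\end{equation}
and equality in~\eqref{eq:inner} is possible only if $F$ and $G$ are both lines.
\end{lem}

\begin{proof}
If $F$ has an own point, let $v_F$ be $k$ at one such point and $0$ elsewhere. The sums of squares in~\eqref{eq:vec} are then $0$.

Suppose that $F$ has no own point, and use the notation above. Let $\mu$ range over the probability distributions on $\GG$. The quantity $\sum_{x\in F}1/d(x)$ is a continuous function of $\mu$ with values in $(0,\infty]$, and it is finite for the uniform distribution. Fix a $\mu$ at which it attains its minimum $W$. All the degrees $d(x)$ are then positive. Since $M(F)\le1$, Lemma~\ref{lem:recip} gives
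\begin{equation}\label{eq:W}
 W\ge M(F)W(F)\ge\rho(F)^2\ge k^2 .
\end{equation}
If $W=k^2$, then all pairs of $F$ are own and $|F|=\rho(F)=k$, that is, $F$ is a line.

Given $G\in\GG$, multiply all weights by $1-\eps$ and add $\eps$ to the weight of $G$. The degree $d(x)$ becomes $d(x)+\eps(\mathbf 1_G(x)-d(x))$. By minimality, the derivative of $\sum_{x\in F}1/d(x)$ at $\eps=0$ is nonnegative. This says that
$$\sum_{x\in F\cap G}\frac1{d(x)^2}\le\sum_{x\in F}\frac1{d(x)}=W .$$
Now define
$$v_F(x):=\frac{k}{W\,d(x)}\qquad(x\in F).$$
The coordinate sum is $k$, and $\sum_{x\in G}v_F(x)^2\le k^2/W\le1$ by~\eqref{eq:W}.

Thus~\eqref{eq:vec} holds for all members, and its inequalities are strict unless $F$ is a line. Only the points of $F\cap G$ contribute to $\langle v_F,v_G\rangle$, so
$$\langle v_F,v_G\rangle^2\le\sum_{x\in G}v_F(x)^2\cdot\sum_{x\in F}v_G(x)^2 .$$
This gives~\eqref{eq:inner} together with the condition for equality.
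\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\FF$ be $r$-cover-free with $|\FF|>n$. The vectors of Lemma~\ref{lem:vec} satisfy the conditions of Lemma~\ref{lem:rankin}, so $n\ge k^2$. The remaining statements follow from~\eqref{eq:upper}. Take $p=k$ if $k$ is a prime power. In general take the least prime $p\ge k$, which is $(1+o(1))k$ by the prime number theorem. \qed

\section{Exactly $(r+1)^2$ points}

An affine plane of order $k$ is a family of $k$-sets on $k^2$ points covering every pair exactly once. It has $k^2+k$ members. We show that on $k^2$ points only families of lines can beat the singletons.

\begin{thm}\label{thm:aff}
Let $n=(r+1)^2$ and let $\FF$ be $r$-cover-free with $|\FF|>n$. Then every member of $\FF$ is a line. Consequently
$$f_r\big((r+1)^2\big)\le(r+1)(r+2),$$
and a family attains this bound if and only if it is an affine plane of order $r+1$.
\end{thm}

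\begin{proof}
By Lemmas~\ref{lem:rankin} and~\ref{lem:vec}, there are two disjoint subfamilies such that $z=(\frac1k,\dots,\frac1k)$ is a convex combination of the vectors of either one. A given member $F$ is missing from at least one of them. So $1=\langle v_F,z\rangle$ is a convex combination of numbers $\langle v_F,v_G\rangle$ with $G\ne F$. By~\eqref{eq:inner} one of these numbers equals $1$, hence $F$ is a line.

Counting own pairs, we get $|\FF|\binom k2\le\binom{k^2}{2}$, that is, $|\FF|\le k^2+k$. Equality means that every pair is covered.
\end{proof}

So $n(r)=(r+1)^2$ if and only if $k^2+1$ edge-disjoint copies of $K_k$ fit into $K_{k^2}$. We do not determine the exact value of $n(r)$ when $r+1$ is not a prime power.

\section{At most $r^2+r+1$ points}

A projective plane of order $r$ is a family of $k$-sets on $r^2+r+1$ points covering every pair exactly once. (For $r=1$ this is a triangle.) It has as many members as points, so it ties with the singletons. No tie occurs earlier.

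\begin{thm}\label{thm:proj}
Let $n\le r^2+r+1$. An $r$-cover-free family on $n$ points has $n$ members if and only if it is the family of all singletons or a projective plane of order $r$.
\end{thm}

\begin{proof}
Let $|\FF|=n$. Let $\FF'$ consist of the members with no own point, and put $m:=|\FF'|$. If $m=0$, then the own points of the $n$ members exhaust $V$, so all members are singletons.

Suppose that $m\ge1$. The other $n-m$ members have distinct own points, so the union of $\FF'$ has at most $m$ points. For $F\in\FF'$ each point of $F$ lies in another member. Hence $v_F(x)\le1$ by~\eqref{eq:vec}, and $\|v_F\|^2\le k$. As in Johnson's bound~\cite{Jo}, the Cauchy--Schwarz inequality and~\eqref{eq:inner} give
$$(mk)^2\le m\,\Big\|\sum_{F\in\FF'}v_F\Big\|^2\le m\big(mk+m(m-1)\big).$$
Therefore $m\ge k^2-k+1=r^2+r+1$. It follows that $m=n=r^2+r+1$ and that~\eqref{eq:inner} is tight for any two members. So all members are lines. They cover $n\binom k2=\binom n2$ distinct pairs, hence they form a projective plane.
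\end{proof}

\section{Slightly more than $(r+1)^2$ points}

The same vectors show that $f_r(n)/n$ does not jump at the threshold.

\begin{thm}\label{thm:above}
Let $n=k^2+s$ with $s\ge0$, and suppose that $\theta:=(18s+6k)/k^2<1$. Then
$$f_r(n)\le\frac{n}{1-\theta}.$$
\end{thm}

For comparison, take $\LL_{p,k}$ with the largest prime $p\le n/k$. For fixed $0<\eps<\frac1{18}$, $n=\lfloor(1+\eps)r^2\rfloor$ and $r\to\infty$ we obtain
$$1+\eps-o(1)\le\frac{f_r(n)}{n}\le\frac1{1-18\eps}+o(1).$$

\begin{proof}[Proof of Theorem~\ref{thm:above}]
We use induction on $k$. The statement is empty for $k\le6$. Let $\FF$ be $r$-cover-free with $N\ge1$ members.

Suppose first that some member has more than $3k$ points. Delete it, and delete its points from the other members. This leaves an $(r-1)$-cover-free family of $N-1$ distinct sets on $n'<n-3k$ points. Put $s':=n'-(k-1)^2$, so that $s'<s-k$. If $s'<0$, then $N-1\le n'$ by Theorem~\ref{thm:main}. Otherwise
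$$18s'+6(k-1)\le\theta k^2-18k\le\theta(k-1)^2,$$
and $N-1\le n'/(1-\theta)$ by induction. In both cases $N\le n/(1-\theta)$.

Now let all members have at most $3k$ points. We use the trace argument behind Welch's bound~\cite{We}. Put $a_F:=1/\|v_F\|^2$ and $A:=\sum_F a_F$. Since $k^2\le|F|\,\|v_F\|^2$, we have $A\le3N/k$. Consider the $n\times n$ matrix
$$Q:=\sum_{F\in\FF}a_F\,v_Fv_F^{\mathsf T}.$$
Its diagonal entries add up to $N$, and its other entries add up to $Ak^2-N$. The sum of the squares of all entries is $\sum_{F,G}a_Fa_G\langle v_F,v_G\rangle^2$. The inner products are nonnegative, so~\eqref{eq:inner} bounds this sum by $N+A^2$. Applying the Cauchy--Schwarz inequality on and off the diagonal, we get
$$\frac{N^2}{n}+\frac{(Ak^2-N)^2}{n^2}\le N+A^2 .$$
Expand the square, drop the term $N^2/n^2$ and multiply by $n/N^2$. This gives
$$1-\frac nN\le\frac{A^2}{N^2}\cdot\frac{n^2-k^4}{n}+\frac{2Ak^2}{Nn}\le\frac9{k^2}\cdot2s+\frac6k=\theta ,$$
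which is the claimed bound.
\end{proof}

\section{Union-free families and frameproof codes}\label{sec:codes}

\subsection{Union-free families}
A family is \emph{$r$-union-free} if distinct subfamilies of at most $r$ members have distinct unions. Such families are exactly the nonadaptive group testing schemes that identify up to $r$ defective items, the members being the items and the points being the tests. For recent results on the uniform case see Liu, Shangguan and Zhang~\cite{LSZ}.

\begin{cor}
Let $r\ge2$. The least $n$ for which some $r$-union-free family on $n$ points has more than $n$ members is at least $r^2$, and it is $(1+o(1))r^2$.
\end{cor}

\begin{proof}
As observed in~\cite{KS}, an $r$-cover-free family is $r$-union-free, since a subfamily of at most $r$ members consists of all the members inside its union. An $r$-union-free family is $(r-1)$-cover-free, since adding a covered member to a subfamily does not change the union. So the number in question lies between $n(r-1)$ and $n(r)$.
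\end{proof}

\subsection{Frameproof codes}
A code $C\subseteq\{0,\dots,q-1\}^\ell$ is \emph{$r$-frameproof} if for every codeword and every choice of at most $r$ other codewords there is a coordinate in which it differs from all of them. The words with exactly one nonzero symbol form such a code of size $(q-1)\ell$. For $q=2$, the least length at which a larger code exists was studied by Guo, Stinson and van Trung~\cite{GST}. Ge, Shangguan and Wang~\cite{GSW} related it to $n(r)$ and thereby carried over the constant of~\cite{SG}. We determine this length asymptotically for every fixed alphabet.

\begin{cor}
Let $q,r,\ell\ge2$. If $(q-1)\ell\le r^2-r$, then every $r$-frameproof code of length $\ell$ has at most $(q-1)\ell$ words. For fixed $q$ and $r\to\infty$, the least $\ell\ge2$ admitting more than $(q-1)\ell$ words is $(1+o(1))r^2/(q-1)$.
\end{cor}

\begin{proof}
Put $n=(q-1)\ell\le r^2-r$, and suppose that $C$ is $r$-frameproof with $n+1$ words. After permuting the symbols in each coordinate, we may assume that $C$ contains the zero word. To each other word $c$ assign the set $\{(i,c_i):c_i\ne0\}$. If such a set were covered by at most $r-1$ others, then in each coordinate $c$ would agree with one of their words or with the zero word. So we have an $(r-1)$-cover-free family of $n$ sets on $n\le(r-1)^2+(r-1)$ points. By Theorem~\ref{thm:proj} it consists of all singletons. Take two of them in different coordinates. The zero word agrees with one of the two corresponding words in every coordinate, a contradiction.

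For the construction let $p$ be the least prime with $p\ge r+q$. Split each vertical set of $\LL_{p,k}$ into $\lceil p/(q-1)\rceil$ groups of at most $q-1$ points, and label the points of each group by distinct nonzero symbols. The groups are the coordinates. A member of $\LL_{p,k}$ has at most one point in a group, and we record its label, or $0$ if there is none. As $\LL_{p,k}$ is $r$-cover-free, the resulting code is $r$-frameproof. It has $p^2$ words, and its length $\ell$ satisfies
$$(q-1)\ell\le k(p+q-2)\le(p-q+1)(p+q-2)<p^2=(1+o(1))r^2 .$$
This completes the proof.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{CH} H.-B. Chen and F. K. Hwang, Exploring the missing link among $d$-separable, $\bar d$-separable and $d$-disjunct matrices, \emph{Discrete Appl. Math.} 155 (2007).

\bibitem{DR} A. G. D'yachkov and V. V. Rykov, Bounds on the length of disjunctive codes, \emph{Problemy Peredachi Informatsii} 18 (1982).

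\bibitem{EFF} P. Erd\H os, P. Frankl and Z. F\"uredi, Families of finite sets in which no set is covered by the union of $r$ others, \emph{Israel J. Math.} 51 (1985).

\bibitem{FFGHS} P. Frankl, Z. F\"uredi, I. Goorevitch, R. Holzman and G. Simonyi, Triangle-free triple systems, arXiv:2405.16452.

\bibitem{Ga} T. Gallai, Kritische Graphen II, \emph{Publ. Math. Inst. Hungar. Acad. Sci.} 8 (1963).

\bibitem{GSW} G. Ge, C. Shangguan and X. Wang, Some intriguing upper bounds for separating hash families, \emph{Sci. China Math.} 62 (2019).

\bibitem{GST} C. Guo, D. R. Stinson and T. van Trung, On tight bounds for binary frameproof codes, \emph{Des. Codes Cryptogr.} 77 (2015).

\bibitem{HH} S.-H. Huang and F. K. Hwang, When is individual testing optimal for nonadaptive group testing?, \emph{SIAM J. Discrete Math.} 14 (2001).

\bibitem{Jo} S. M. Johnson, A new upper bound for error-correcting codes, \emph{IRE Trans. Inform. Theory} 8 (1962).

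\bibitem{KS} W. H. Kautz and R. C. Singleton, Nonrandom binary superimposed codes, \emph{IEEE Trans. Inform. Theory} 10 (1964).

\bibitem{LSZ} M. Liu, C. Shangguan and C. Zhang, Sharp asymptotic bounds for uniform union-free hypergraphs, arXiv:2605.11949.

\bibitem{Ra} R. A. Rankin, The closest packing of spherical caps in $n$ dimensions, \emph{Proc. Glasgow Math. Assoc.} 2 (1955).

\bibitem{Se} A. Seb\H o, Color-critical graphs and hereditary hypergraphs, preprint (2019).

\bibitem{SG} C. Shangguan and G. Ge, New bounds on the number of tests for disjunct matrices, \emph{IEEE Trans. Inform. Theory} 62 (2016).

\bibitem{St} M. Stehl\'\i k, Minimal connected $\tau$-critical hypergraphs, \emph{Graphs Combin.} 22 (2006).

\bibitem{We} L. R. Welch, Lower bounds on the maximum cross correlation of signals, \emph{IEEE Trans. Inform. Theory} 20 (1974).

\end{thebibliography}

\end{document}
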